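\documentclass[12pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\P{\mathbb P}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\HH{\mathbb H}
\def\cG{\mathcal G}\def\1{\mathbf 1}\def\Arm{\mathsf{Arm}}
\DeclareMathOperator*{\avg}{avg}

\title{Almost exponential decay of loop sizes in the loop $O(n)$ model with $n>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n>2$ and every edge weight $x>0$, the loop $O(n)$ model on the hexagonal lattice has a translation-invariant Gibbs measure under which the diameter of a loop has tail at most $\exp(-r/C^{\log^*r})$. Up to the factor $C^{\log^*r}$, this is the predicted exponential decay, which was known for large $n$ and for small $x$. As in the proof by Ray and Spinka that the random-cluster transition is discontinuous for $q>4$, the hypothesis on the loop weight enters through the drift of a height function. We combine this drift with reflection positivity, and use neither integrability nor positive association.
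\end{abstract}

\section{Main results}

The loop $O(n)$ model describes disjoint random loops on the hexagonal lattice $\HH$. We view the faces of $\HH$ as the vertices of the triangular lattice $\T$ and call them \emph{sites}. The vertices of $\HH$ are then the triangles of $\T$. Let $n,x>0$ and let $\Omega$ be a finite set of sites with connected complement. A configuration $\omega$ is a collection of disjoint cycles of $\HH$ that surround only sites of $\Omega$, and its probability is
\[ \P_\Omega(\omega)=\frac{x^{|\omega|}\,n^{\ell(\omega)}}{Z(\Omega)}, \]
where $|\omega|$ counts edges and $\ell(\omega)$ counts loops. Gibbs measures are defined by the usual DLR equations; see \cite{DPSS}.

The value $n=2$ is expected to be a threshold. For $n\le2$, Nienhuis \cite{Nie} predicted a phase with macroscopic loops, which has been established for part of the parameter range \cite{DGPS,GHZ}. For $n>2$, loop sizes should have exponential tails for every $x$ \cite{BN,PS}. The same threshold appears in the planar random-cluster model, whose interfaces are loops of weight $\sqrt q$. On the square lattice, its transition is discontinuous for $q>4$. This was proved in \cite{DGHMT} using the integrability of the six-vertex model, and by Ray and Spinka \cite{RS} using its invariance under reversal of all arrows. Neither tool is available for the loop $O(n)$ model with general parameters. We show that a loop weight larger than two is nevertheless enough to make loops short.

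Let $\log^*r$ be the number of times one must take the logarithm of $r$ to reach a number at most $1$.

\begin{thm}\label{thm:main}
Let $n>2$ and $x>0$. There are a Gibbs measure $\P$ for the loop $O(n)$ model, invariant under all symmetries of $\HH$, and a constant $C$, such that for every vertex $u$ and every $r\ge C$,
\[ \P(u\text{ lies on a loop or an infinite path of diameter at least }r)\le \exp\big(-r/C^{\log^*r}\big). \]
\end{thm}

In particular, $\P$-almost surely there is no infinite path, and each site is surrounded by finitely many loops. For $n\ge1$ and $x\le1/\sqrt n$, it is shown in \cite[Theorem~2]{DGPS} that the periodic Gibbs measure is unique, and that under it either the largest loop around the origin has a diameter with exponential tails, or infinitely many loops surround the origin. Theorem~\ref{thm:main} rules out the second alternative, so the decay is exponential when $n>2$ and $x\le1/\sqrt n$.

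For larger $x$, the theorem falls short of the full prediction in two ways. The rate carries the factor $C^{\log^*r}$, and the bound concerns the measures that we construct rather than all Gibbs measures.

Exponential decay was previously proved for all $x$ when $n$ is sufficiently large, for a suitable class of domains \cite{DPSS}. It was also proved for all $n>1$ when $x<1/\sqrt3+\varepsilon(n)$ \cite{GM}, improving on \cite{Tag}. The analogous conjecture for the spin $O(n)$ model was settled recently \cite{OAI1,DHY}, but the relation between the spin and loop models is only heuristic.

\bigskip

Write $n=e^\lambda+e^{-\lambda}$ with $\lambda>0$. The argument in \cite{RS} rests on the fact that the Baxter--Kelland--Wu height function \cite{BKW} performs a random walk with drift along nested loops. We use a version of this height function in which the walk drifts away from $0$ on both sides. For this walk, $\tanh(\lambda h)$ is a bounded martingale. It therefore jumps on average across a loop separating heights $0$ and $1$, whatever the other loops do. On the other hand, we show by reflection positivity that a bounded field is very unlikely to jump along a long wall. This leaves loops that are so dense that they produce no visible wall, and we exclude those by an estimate of McBryan--Spencer type \cite{MS}.

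Several ingredients have earlier sources. The height weights are those of Pasquier \cite{Pas}. Reflection positivity and chessboard estimates go back to \cite{FILS}, and were applied to loop models in \cite{CPS}. Our strip inequality is a relative of the Carne--Varopoulos bound \cite{Car,Var} and of the Lyons--Zheng decomposition \cite{LZ}. Oblique mirrors were used to control two-point functions in \cite{AD}, and reflection positivity was recently used to find scaling limits of height functions \cite{DKLM,OAI2}.

We now state the estimate from which Theorem~\ref{thm:main} will be deduced. Let $e_1,e_2,e_3$ be the unit vectors of $\T$ at angles $0,2\pi/3,4\pi/3$, and set
\[ v_1=e_2-e_3,\quad v_2=e_3-e_1,\quad v_3=e_1-e_2,\qquad y_i(z)=\tfrac23\langle z,v_i\rangle. \]
Then $v_1+v_2+v_3=0$, $y_i(v_i)=2$, and $y_i(v_j)=-1$ for $j\ne i$. The lattice lines $\{y_i=k\}$, $k\in\Z$, are the \emph{rows of direction $i$}, and $v_i$ is normal to them. Distances are measured in the norm $|z|=\max_i|y_i(z)|$, and $\Lambda(p,D)$ denotes the ball of radius $D$ around $p$. A \emph{strip} is the region between two parallel rows, and its \emph{height} is the difference of their indices. An event is \emph{determined in} a region if it depends only on edges of $\HH$ that meet it.

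Let $A$ be determined in a strip $S$. Reflect $A$ in the top row of $S$, reflect the result in the top row of the reflected strip, and so on. The \emph{column} $A^{[k]}$ is the intersection of the first $k$ events obtained in this way, starting with $A$. Given a family $\cG$ of measures, put
\[ \zeta_S(A)=\limsup_{k\to\infty}\ \sup_{\P\in\cG}\P(A^{[k]})^{1/k}. \]
Finally, let $\Arm(p,D)$ be the event that $\omega$ contains a path that starts in a triangle at the site $p$ and leaves $\Lambda(p,D)$. It is determined in each of the strips $S_i(p,D)=\{|y_i-y_i(p)|\le D\}$.

\begin{thm}\label{thm:col}
Let $n>2$ and $x>0$. There is a non-empty family $\cG$ of infinite-volume weak limits of the measures $\P_\Omega$, invariant under the symmetries of $\T$, with the following properties.
\begin{enumerate}
\item[(a)] If events $A_j$ are determined in parallel strips $S_j$ with disjoint interiors, then $\P(\bigcap_jA_j)\le\prod_j\zeta_{S_j}(A_j)$ for every $\P\in\cG$.
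\item[(b)] The quantity $\beta(D)=-\log\zeta_{S_i(p,D)}(\Arm(p,D))$ satisfies $\beta(D)/\log D\to\infty$.
\end{enumerate}
\end{thm}

By symmetry, $\beta(D)$ does not depend on $p$ or $i$. Section~\ref{sec:deduce} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:col}, and Section~\ref{sec:proof} proves Theorem~\ref{thm:col}. Throughout, $c$ and $C$ are positive constants that depend only on $n$ and $x$.

\section{Deducing Theorem~\ref{thm:main} from Theorem~\ref{thm:col}}\label{sec:deduce}

We start with two consequences of part (a) alone. First, $\zeta_S$ is monotone, and expanding the column of a union gives
\begin{equation}\label{eq:sub} \zeta_S(A\cup A')\le\zeta_S(A)+\zeta_S(A'). \end{equation}
Second, suppose that $A$ is determined both in $S$ and in $S'$, where $S$ has direction $i$ and height $H$, and $S'$ has any direction and height at most $20H$. Every fortieth event in the column over $S$ is a translate of $A$ by a multiple of $20Hv_i$. The corresponding translates of $S'$ have disjoint interiors, so
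\begin{equation}\label{eq:change} \zeta_S(A)\le\zeta_{S'}(A)^{1/40}. \end{equation}

Let $r\ge100D$ and $J=\lfloor r/4D\rfloor$. A path realizing $\Arm(p,r)$ first leaves $\Lambda(p,\lceil r/2\rceil)$ through one of its six sides, say of direction $i$. Before doing so, it passes by sites $p_1,\dots,p_J$ on rows of direction $i$ spaced $2D$ apart. Hence $\Arm(p,r)$ is covered by at most $6(2r)^J$ events of the form $\bigcap_j\Arm(p_j,D)$, each determined in $\Lambda(p,r)$. By (a), each of them has $\zeta_{S_i(p,r)}\le e^{-J\beta(D)}$. Using \eqref{eq:sub} and \eqref{eq:change}, we get
\[ e^{-\beta(r)}\le6(2r)^Je^{-J\beta(D)/40}. \]
Thus, for large $r$,
\begin{equation}\label{eq:rec} \frac{\beta(r)}r\ge c\,\frac{\beta(D)}D\qquad\text{whenever }D\le r/100\text{ and }\beta(D)\ge200\log r. \end{equation}

By (b), we may take $D=\lceil\sqrt r\rceil$, which gives $\beta(r)\ge\sqrt r$ for large $r$. Knowing this, we may instead take $D=\lceil(200\log r)^2\rceil$. We iterate this choice until $D$ falls below a large constant, which takes at most $2\log^*r+C$ steps. We obtain $\beta(r)\ge r/C^{\log^*r}$, and then (a) gives
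\begin{equation}\label{eq:arm} \P(\Arm(p,r))\le\exp(-r/C^{\log^*r})\qquad\text{for all }\P\in\cG\text{ and }r\ge C. \end{equation}

Under $\P_\Omega$, the conditional law inside a finite region depends on the exterior only through the edges entering the region and the way they are paired outside it. By \eqref{eq:arm}, this pairing is determined within a bounded distance with probability close to one. The DLR equations therefore pass to the limit, and each $\P\in\cG$ is a Gibbs measure. Now average one such measure over the point symmetries and over large sets of translations, and take a weak limit. The bound \eqref{eq:arm} persists because $\Arm(p,r)$ is a local event. The limit is thus an invariant Gibbs measure, by the same reasoning, and it satisfies Theorem~\ref{thm:main}. \qed

\section{The height functions and proof of Theorem~\ref{thm:col}}\label{sec:proof}

Section~\ref{sec:height} defines two height functions. Section~\ref{sec:measures} constructs $\cG$ and proves part (a). Section~\ref{sec:strip} contains the basic inequality, which we apply to one height function in Section~\ref{sec:walls} and to the other in Section~\ref{sec:vortex}. Part (b) is proved in Section~\ref{sec:final}.

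\subsection{The height functions}\label{sec:height}

Let $\psi:\Z\to(0,\infty)$ satisfy $\psi(a-1)+\psi(a+1)=n\psi(a)$. A \emph{height function} on $\Omega$ with boundary value $b$ is a map $h:\T\to\Z$ that equals $b$ off $\Omega$ and changes by at most $1$ between neighbors. A triangle has weight $1$ if $h$ is constant on it, and weight $x(\psi(a)/\psi(a'))^{1/6}$ if its corners have heights $a,a',a'$ with $a\ne a'$. The weight of $h$ is the product over all triangles.

The edges separating different heights form a loop configuration $\omega$. A loop turns six more times towards its interior than away from it. It therefore contributes $x^{\text{length}}\psi(a')/\psi(a)$, where $a'$ is the height just inside and $a$ the height just outside. Summing from the innermost loops outwards shows that, for any $\psi$ and $b$, the height functions with level lines $\omega$ have total weight $x^{|\omega|}n^{\ell(\omega)}$. Given $\omega$, the heights form a Markov chain indexed by the tree of regions cut out by the loops, which steps from $a$ to $a'=a\pm1$ with probability $\psi(a')/(n\psi(a))$.

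The \emph{oriented model} is the case $\psi(a)=e^{\lambda a}$, $b=0$. Orient each loop so that the higher side is on its left. The weight is then $x^{|\omega|}e^{\lambda W/2\pi}$, where $W$ is the total turning angle of the loops.

The \emph{two-sided model} is the case $\psi(a)=\cosh(\lambda a)$. Here we multiply the weight by $\psi(b)^2/Z(\Omega)$ and allow all $b\in\Z$. This defines an infinite measure $\nu_\Omega$. The chain is reversible with respect to $\psi^2$, so for every site $p$,
\begin{equation}\label{eq:nu} \nu_\Omega(\omega,\ h(p)=a)=\psi(a)^2\,\P_\Omega(\omega), \end{equation}
and given $\omega$ and $h(p)$, the heights follow the same chain started from the region of $p$. Since $\sinh(\lambda a)$ satisfies the same recursion as $\psi$, the field
\[ \varphi=\tanh(\lambda h) \]
is a martingale along every path of the tree.

\subsection{The measures}\label{sec:measures}

We need reflection positivity in all three directions at once, which tori do not provide. We obtain it in the limit from hexagons whose shape is optimized.

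A \emph{hexagon} is a set $\Omega=\{z\in\T:-a_i\le\langle z,e_i\rangle\le b_i\text{ for }i=1,2,3\}$. Consider hexagons $\Omega=\Omega_N$ whose six parameters are $N+o(N)$. Fix a direction and index its rows by $y$. For large $N$, any fixed row meets the two sides of $\Omega$ that are perpendicular to it. Let $\Omega_y^-$ be the union of the part of $\Omega$ on or below row $y$ with its mirror image, and define $\Omega_y^+$ in the same way from the part above. These are again hexagons with parameters $N+o(N)$.

A \emph{state} of a row is an integer function on it that changes by at most $1$ between neighbors and is constant on each of the two half-rows outside $\Omega$. We identify rows of equal parity by translation along $v_i$. For states $\sigma,\sigma'$ of adjacent rows, let $Q(\sigma,\sigma')$ be the product of the weights of the triangles between them. It is zero if the states are incompatible or differ outside $\Omega$. By mirror symmetry, $Q$ is a symmetric matrix on the states of even and odd rows. Let $u_y^-(\sigma)$ and $u_y^+(\sigma)$ be the total weights of the heights below and above row $y$, given its state $\sigma$. For every $\psi$ and $b$,
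\begin{equation}\label{eq:u} u^-_{y+1}=Qu^-_y,\qquad u^+_{y-1}=Qu^+_y,\qquad \langle u_y^-,u_y^+\rangle=Z(\Omega),\qquad\|u_y^\pm\|^2=Z(\Omega_y^\pm). \end{equation}

Let $\mathcal H_N$ be the set of hexagons with all parameters in $[0.9N,1.1N]$. There is a constant $f$ such that $\log Z(\Omega)=f|\Omega|+o(N^2)$ uniformly on $\mathcal H_N$. To see this, view loops as the interfaces of a $\pm1$ spin configuration. Flipping one spin changes the weight by a bounded factor, so freezing a sparse grid of spins has a negligible cost and splits $\Omega$ into independent boxes. Choose $\mu_N\to0$ so slowly that the error term is $o(\mu_NN^2)$. With $\varrho(z)=\max_i|\langle z,e_i\rangle|$, define
\[ \Phi_N(\Omega)=\log Z(\Omega)-f|\Omega|+\mu_N\sum_{z\in\Omega}\Big(1-\frac{\varrho(z)}N\Big). \]
Call a sequence $\Omega_N\in\mathcal H_N$ \emph{optimal} if $\Phi_N(\Omega_N)\ge\max_{\mathcal H_N}\Phi_N-o(1)$. The last sum is largest for $\{\varrho\le N\}$, so the parameters of an optimal sequence are $N+o(N)$.

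\begin{lemma}\label{lem:opt}
Let $(\Omega_N)$ be optimal. Then so is its image under any fixed symmetry of $\T$. For every fixed row $y$, the sequences $\Omega_y^-$ and $\Omega_y^+$ are optimal, and
\[ Z(\Omega_y^-)Z(\Omega_y^+)=(1+o(1))Z(\Omega)^2. \]
\end{lemma}

\begin{proof}
Symmetries fixing the origin preserve $\Phi_N$. Put $U(\Omega)=\mu_N\sum_{z\in\Omega}\varrho(z)/N$ and fix a lattice vector $t$. The second difference $\varrho(z+t)+\varrho(z-t)-2\varrho(z)$ is bounded, and it vanishes except near six rays. Hence
\[ U(\Omega+t)+U(\Omega-t)-2U(\Omega)=O(\mu_N)=o(1). \]
Optimality gives $U(\Omega\pm t)\ge U(\Omega)-o(1)$. So $U(\Omega+t)=U(\Omega)+o(1)$, and translates are optimal.

The reflection $\theta$ in row $y$ of direction $i$ satisfies $\varrho(\theta z)=\varrho(z-yv_i)$. Therefore $U(\Omega_y^-)+U(\Omega_y^+)=U(\Omega)+U(\Omega-yv_i)$. Since $|\Omega_y^-|+|\Omega_y^+|=2|\Omega|$,
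\[ \Phi_N(\Omega_y^-)+\Phi_N(\Omega_y^+)=2\Phi_N(\Omega)+\log\frac{Z(\Omega_y^-)Z(\Omega_y^+)}{Z(\Omega)^2}+o(1). \]
The logarithm is non-negative by \eqref{eq:u} and Cauchy--Schwarz. Both claims now follow from the optimality of $\Omega$.
\end{proof}

From now on, $\lim$ denotes the limit as $N\to\infty$ along a fixed free ultrafilter. We let $\cG$ be the set of measures $\lim\P_{\Omega_N}$, where $(\Omega_N)$ ranges over optimal sequences.

By \eqref{eq:u}, the functions $y\mapsto\log\|u_y^\pm\|$ are convex. By Lemma~\ref{lem:opt}, their sum is $\log Z(\Omega)+o(1)$. So each is affine up to $o(1)$ on bounded intervals. We divide $Q$ by $\|u_1^-\|/\|u_0^-\|$ and rescale the vectors, keeping the first two relations in \eqref{eq:u}, so that
\[ \langle u_y^-,u_y^+\rangle=1\quad\text{and}\quad\lim\|u_y^\pm\|=1\qquad\text{for every fixed }y. \]
This normalization is the same for all $\psi$ and $b$.

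Let $A$ be a local event determined on one side of row $y$, say below it, and let $\theta$ be the reflection in this row. Restricting the sum that defines $u_y^-$ to $A$ and applying Cauchy--Schwarz gives $\P_\Omega(A)^2\le(1+o(1))\P_{\Omega_y^-}(A\cap\theta A)$. Thus
\begin{equation}\label{eq:RP} \text{for every }\P\in\cG\text{ there is }\P'\in\cG\text{ with }\P'(A\cap\theta A)\ge\P(A)^2. \end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:col}(a)]
All events considered here and below are local. Let $A$ be determined in the strip $S$ between rows $y$ and $y+H$. Let $M$ be the transfer matrix across $S$ in the oriented model, restricted to $A$. If $0\le g\le u_y^-$, then Jensen's inequality for the spectral measure of $M^{\mathsf T}M$ gives
\[ \|Mg\|^2\le\|g\|^{2-2/k}\,\langle u_y^-,(M^{\mathsf T}M)^ku_y^-\rangle^{1/k}. \]
The inner product equals $1+o(1)$ times the probability of $A^{[2k]}$ in the hexagon $\Omega^-_{y+kH}$, which is optimal. Letting $N\to\infty$ and then $k\to\infty$ yields $\lim\|Mg\|\le\zeta_S(A)\lim\|g\|$. Also $0\le Mg\le u^-_{y+H}$. Apply this successively to the strips $S_j$ and to the gaps between them, using the sure event in the gaps.
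\end{proof}

\subsection{The strip inequality}\label{sec:strip}

Call a sequence $g=(g_N)$ of non-negative vectors on a row \emph{tame} if $\sup_j\lim\|Q^jg\|<\infty$. Tameness is preserved by sums, by constant multiples, by applying $Q$, and by passing to smaller non-negative vectors. A function of the heights is \emph{odd} about a row if it changes sign when the heights are reflected in that row.

\begin{lemma}\label{lem:strip}
Let $g$ be tame. Then $\lim\|Qg\|\le\lim\|g\|$. Moreover, let $M$ be the transfer matrix across a strip of height $2w$ with all weights multiplied by $e^{\xi-\xi^2}$, where $\xi$ is determined in the strip and odd about its middle row. Then $Mg$ is tame and $\lim\|Mg\|\le\lim\|g\|$.
\end{lemma}

\begin{proof}
Since $Q$ is symmetric, $\|Qg\|\le\|g\|^{1-1/j}\|Q^jg\|^{1/j}$. Letting $N\to\infty$ and then $j\to\infty$ proves the first claim.

Entrywise, $M\le e^{1/4}Q^{2w}$. So $Mg$ is tame, and we may assume that $\lim\|g\|$ and $\lim\|Mg\|$ are positive. Let $g'$ be the constant multiple of $Mg$ with $\lim\|g'\|=\lim\|g\|$. The vector $v=\sqrt{g^2+g'^2}$ is tame.

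Fix the state $\sigma$ of the middle row. The lower half of the strip and the reflection of the upper half range over the same set of configurations $\alpha$, with the same weights $w_\alpha$. Write $g_\alpha$ for the value of $g$ on the outer row of $\alpha$, and similarly for $g'$ and $v$. The contribution of $\sigma$ to $\langle g',Mg\rangle$ is
\[ \sum_{\alpha,\alpha'}w_\alpha w_{\alpha'}g_\alpha g'_{\alpha'}e^{\xi-\xi^2}\le\Big(\sum_\alpha w_\alpha\frac{g_\alpha^2}{v_\alpha}\sum_{\alpha'}w_{\alpha'}\frac{g'^2_{\alpha'}}{v_{\alpha'}}\Big)^{1/2}\Big(\sum_{\alpha,\alpha'}w_\alpha w_{\alpha'}v_\alpha v_{\alpha'}e^{2\xi-2\xi^2}\Big)^{1/2}, \]
where terms with $v=0$ are omitted. The first factor is at most $\frac12(Q^wv)(\sigma)$, by the inequality of arithmetic and geometric means. In the second, exchanging $\alpha$ and $\alpha'$ changes the sign of $\xi$, and $\cosh(2\xi)e^{-2\xi^2}\le1$. So the second factor is at most $(Q^wv)(\sigma)$. Summing over $\sigma$ and using the first claim,
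\[ \lim\|g\|\|Mg\|=\lim\langle g',Mg\rangle\le\tfrac12\lim\|Q^wv\|^2\le\tfrac12\lim\|v\|^2=\lim\|g\|^2.\qedhere \]
\end{proof}

In both applications there are two distinguished sites $o_-$ and $o_+$. We say that some sets are \emph{separated in direction $i$} if their images under $y_i$ are pairwise disjoint and lie strictly between $y_i(o_-)$ and $y_i(o_+)$.

\subsection{Walls in the two-sided model}\label{sec:walls}

Fix an optimal sequence and sites $o_\pm$. For a local function $F$ of the heights, put
\[ \langle F\rangle=\lim\nu_{\Omega_N}\big(F\,\1\{|h(o_-)|\le1,\ |h(o_+)|\le1\}\big). \]

\begin{lemma}\label{lem:avg}
Let $S_1,\dots,S_m$ be strips of direction $i$ that are separated in direction $i$. For each $l$, let $w_l\ge1$ be an integer. For finitely many rows $y$, let $\xi_{l,y}$ be a local function that is odd about $y$ and is determined in the strip from $y-w_l$ to $y+w_l$, which is contained in $S_l$. Then
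\[ \Big\langle\exp\Big(\sum_l\frac1{2w_l}\sum_y(\xi_{l,y}-\xi_{l,y}^2)\Big)\Big\rangle\le C. \]
\end{lemma}

\begin{proof}
For each $l$, the inner expression is an average over the residue classes of $y$ modulo $2w_l$. By Jensen's inequality, it suffices to keep one class for each $l$ and drop the factor $1/2w_l$. The strips of the remaining functions then have disjoint interiors.

Say that $o_-$ lies below $o_+$. On the row of $o_\pm$, let $g^\pm$ be the direct sum over $b$ of the vectors $\psi(b)\1\{|h(o_\pm)|\le1\}u^\pm$. By \eqref{eq:nu} applied in the doubled hexagons, $\lim\|Q^jg^\pm\|^2\le1+2\cosh^2\lambda$ for every $j$. So $g^-$ is tame. The quantity to be bounded is the inner product of $g^+$ with the image of $g^-$ under a product of matrices as in Lemma~\ref{lem:strip}. It is therefore at most $\lim\|g^-\|\|g^+\|\le C$.
\end{proof}

Fix distinct directions $i,j$, and let $s$ be a power of two. A \emph{cell} of size $s$ is the set $B$ of sites in a rhombus $z_0+[0,s)v_i+[0,s)v_j$ with $z_0\in s(\Z v_i+\Z v_j)$. It has $3s^2$ sites. The pair $(B,B+sv_i)$ is a \emph{window} of type $(i,j)$ and size $s$, and its \emph{neighborhood} is $\Lambda(z_0,20s)$. The \emph{jump} of a function across the window is its average on $B+sv_i$ minus its average on $B$.

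\begin{proposition}\label{prop:wall}
Let $L\ge C$. Consider $m$ windows of type $(i,j)$ and sizes at least $e^L$, whose neighborhoods are separated in directions $i$ and $j$. Then
\[ \big\langle\1\{\text{the jump of }\varphi\text{ across each window has modulus at least }L^{-1/20}\}\big\rangle\le C\exp(-mL^{1/8}). \]
\end{proposition}

\begin{proof}
We write a jump as a sum of fluxes through rows of direction $i$. Reflections in direction $j$ will show that each flux is small, and reflections in direction $i$ that the fluxes nearly cancel.

\medskip\noindent\emph{Choosing a scale.} Consider one window, and let $B^*=B\cup(B+sv_i)$. For a power of two $r\le e^{L/2}$, let $F(z)$ be the average of $\varphi$ over the sites of $\Lambda(z,r)$, and put
\[ g(z)=F(z+rv_i)-F(z),\qquad g'(z)=F(z-2rv_j)-F(z). \]
The function $g(z)$ is odd about the row $\{y_i=y_i(z)+r\}$, and $g'(z)$ is odd about the row $\{y_j=y_j(z)-2r\}$. Each is determined within distance $3r$ of its row.

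The Fourier multiplier taking $\varphi$ to $g'$ has modulus at most $C\min(r|k|,1/(r|k|))$ at frequency $k$ in the Brillouin zone. Its squares are therefore summable over dyadic $r$, uniformly in $k$. Apply Plancherel's theorem to the restriction of $\varphi$ to the neighborhood of the window. As $|\varphi|\le1$, this gives $\sum_r\sum_{z\in B^*}g'(z)^2\le Cs^2$. There are at least $cL$ values of $r$, so every configuration has one for which
\begin{equation}\label{eq:quiet} \sum_{z\in B^*}g'(z)^2\le Cs^2/L. \end{equation}

\medskip\noindent\emph{Row sums.} Fix $r$, and let $\alpha=\frac rs\sum_{0\le p<s/r}\1_{B+prv_i}$. This function takes values in $[0,1]$, is supported in $B^*$, and has total variation at most $2$ along every row of direction $i$. Choose $6s$ consecutive rows of direction $i$ covering $B^*$, and write $\avg$ for the average over them. Define
\[ Y_y=\frac1{\sqrt{rs}}\sum_{y_i(z)=y}\alpha(z)g(z),\qquad Y'_y=\frac1{\sqrt{rs}}\sum_{y_i(z)=y}\alpha(z)g'(z),\qquad I_y=\frac6s\sum_{\substack{z\in B^*\\y_i(z)=y}}g'(z)^2. \]
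Replacing $\varphi$ by $F$ changes the jump by $O(r/s)$. Telescoping then shows that the jump equals $X+O(r/s)$, where
\[ X=\frac1{3\sqrt{rs}}\sum_yY_y. \]
Next, $g(z)-g'(z)$ is an increment of $F$ along the vector $r(v_i+2v_j)$, which is parallel to the rows and has length $3r$. Summation by parts gives $Y_y=Y'_y+O(\sqrt{r/s})$. Note also that $I_y\le C$, that $r/s\le e^{-L/2}$, and that \eqref{eq:quiet} implies $\avg I_y\le C/L$.

\medskip\noindent\emph{Two exponential bounds.} Set $\kappa=L^{1/5}$ and $\tau=L^{7/20}$, and associate to the window the variables
\[ V_1=\exp\big(\tfrac\kappa2|X|-\kappa^2\avg Y_y^2\big),\qquad V_2=\avg e^{G_y},\quad\text{where }G_y=(\tau|Y'_y|-\tau^2I_y)_+. \]
Take any $m'$ of the windows, with a fixed scale $r$ in each. Lemma~\ref{lem:avg} in direction $i$, with $w=3r$ and the functions $\pm\kappa\sqrt{r/s}\,Y_y$, gives
\[ \Big\langle\prod V_1\Big\rangle\le C2^{m'}. \]
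For $V_2$, expand the product of averages, so that one row $y$ is chosen in each window. The sites of this row have distinct values of $y_j$. So we may apply Lemma~\ref{lem:avg} in direction $j$, with $w=3r$ and the functions $\pm6\tau\sqrt{r/s}\,\alpha(z)g'(z)$ for $z$ in the row. Since $e^{G_y}\le1+\sum_\pm e^{\pm\tau Y'_y-\tau^2I_y}$, we obtain
\[ \Big\langle\prod V_2\Big\rangle\le C3^{m'}. \]

\medskip\noindent\emph{Conclusion.} Suppose that the jump across a window has modulus at least $L^{-1/20}$, and that $r$ satisfies \eqref{eq:quiet}. We claim that $\max(V_1,V_2)\ge\exp(L^{1/7})$. We may assume that $V_2\le\exp(L^{1/5})$. As $(1+\log t)^2$ is concave for $t\ge1$, we have $\avg G_y^2\le(1+L^{1/5})^2$. From $|Y'_y|\le\tau I_y+G_y/\tau$ and $I_y\le C$, we get
\[ \avg Y_y^2\le C\big(\tau^2L^{-1}+\tau^{-2}L^{2/5}+e^{-L/2}\big)\le CL^{-3/10}. \]
Hence $\log V_1\ge\frac14L^{3/20}-CL^{1/10}\ge L^{1/7}$, which proves the claim.

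On the event in the proposition, the same one of $V_1,V_2$ is thus at least $\exp(L^{1/7})$ in at least half of the windows. Sum over the choice of these windows and of their scales, and apply Markov's inequality. The result is at most $C(CL)^m\exp(-mL^{1/7}/2)$, which suffices.
\end{proof}

\subsection{Vortices in the oriented model}\label{sec:vortex}

A \emph{bend} is a path of three edges of $\HH$ with three different directions. For each $i$, one of its edges crosses a row of direction $i$.

\begin{proposition}\label{prop:vortex}
There is $c_0\in(0,1]$ with the following property. Let $m\ge2$ be even and $R\ge C$. Consider $m$ bends such that the balls of radius $R$ around them are separated in all three directions. Then, for every optimal sequence,
\[ \lim\P_{\Omega_N}(\text{one loop contains all the bends and borders both }o_-\text{ and }o_+)\le(CR^{-c_0})^m. \]
\end{proposition}

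\begin{proof}
Place a \emph{vortex} at the center of each bend, and declare half of them sources and half sinks. Consider loop configurations that contain the bends, oriented so that the orientation reverses exactly at the vortices, as prescribed. The increments of $h$ are still defined in every triangle, but they sum to $\pm2$ around a vortex. Define $h(o_\pm)$ by summing increments along a path from outside $\Omega_N$ that avoids the convex hull of the bends. Give such a configuration the weight
\begin{equation}\label{eq:vw} x^{|\omega|}\exp\big(\lambda W/2\pi-\lambda h(o_-)-\lambda h(o_+)\big)/Z(\Omega_N). \end{equation}
The terms $h(o_\pm)$ will compensate for spiraling around the vortices, as in the quantum-group symmetry of the model \cite{PSal}. In this proof, $\langle F\rangle$ denotes the limit of the weighted sum of a local function $F$ of the increments.

Suppose that $\omega$ belongs to the event in the proposition. Any other loop surrounds both of $o_\pm$ or neither, so its two orientations contribute $n$ to \eqref{eq:vw}. The distinguished loop has two orientations that reverse at every bend. They contribute reciprocal factors, whose sum is at least $2$. The probability we want is therefore at most $n/2$ times the sum of $\langle1\rangle$ over the at most $2^m$ choices of sources. It remains to show that $\langle1\rangle\le(CR^{-c_0})^m$.

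\medskip\noindent\emph{The strip inequality with vortices.} Write $\nabla_ih(z)=h(z+v_i)-h(z)$. Choose a site $z_l$ next to the $l$th bend. Let $\xi_y$ be a linear combination of the $\nabla_ih(z)$ with $y_i(z)=y-1$ and $10\le|z-z_l|\le R-10$ for some $l$. We claim that
\begin{equation}\label{eq:vstrip} \Big\langle\exp\Big(\frac12\sum_y(\xi_y-\xi_y^2)\Big)\Big\rangle\le C^m. \end{equation}

Slide each vortex along its bend to the edge that crosses a row of direction $i$. This changes the weight by a factor of at most $C^m$ and does not affect the $\xi_y$. A vortex now acts on the states of its row by changing one increment from $\pm1$ to $\mp1$, keeping the heights on the left fixed. This is a partial isometry. By Jensen's inequality, we may keep only the $y$ of one parity and drop the factor $\frac12$. We may also discard the at most $m$ functions $\xi_y$ for which row $y$ contains a vortex, since $\xi-\xi^2\le\frac14$.

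Say that $o_-$ lies below $o_+$, and put $g^\pm=e^{-\lambda h(o_\pm)}u^\pm$ on the row of $o_\pm$. The oriented model has $\mathbb E\,e^{-2\lambda h(o)}=1$ for every site $o$, so $\lim\|g^\pm\|=1$. Thus \eqref{eq:vstrip} follows from Lemma~\ref{lem:strip}, provided that every vector $g$ obtained from $g^-$ by a fixed product of matrices $Q$ and vortex operators is tame.

Up to a factor $1+o(1)$, $\|Q^jg\|^2$ is the total weight \eqref{eq:vw} in a doubled hexagon. Its distinguished sites are $o=o_-$ and the mirror image $o'$ of $o$, and each vortex is at bounded distance from $o$ or from $o'$. Here ``bounded'' means uniformly in $j$ and $N$. A loop without vortices contributes $n$ or $2$, and so at most $n$. It suffices to check that each of the boundedly many arcs $\eta$ between consecutive vortices on a loop contributes a bounded factor.

Let $\Theta_p(\eta)$ be the total change of the argument of $\eta-p$. By Hopf's secant argument \cite{Hop}, the turning angle of a simple polygonal arc from $a$ to $b$ equals $\Theta_a(\eta)+\Theta_b(\eta)$. The contribution of $\eta$ to $h(o)$ is $\Theta_o(\eta)/2\pi+O(1)$, and likewise for $o'$. So the exponent contributed by $\eta$ is
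\[ \frac\lambda{2\pi}\big(\Theta_a+\Theta_b-\Theta_o-\Theta_{o'}\big)(\eta)+O(1). \]
The arc crosses any segment of bounded length a bounded number of times. Consequently, $\Theta_p-\Theta_{p'}$ is bounded when $p$ and $p'$ are at bounded distance, and every $\Theta_p$ is bounded when $a$ and $b$ are at bounded distance. The first fact handles arcs with one end near $o$ and the other near $o'$, and the second handles all other arcs. This proves \eqref{eq:vstrip}.

\medskip\noindent\emph{A logarithmic test function.} For $20\le r\le R/4$, consider the hexagonal circuit with corners $z_l\pm rv_1,z_l\pm rv_2,z_l\pm rv_3$, made of $6r$ steps $\pm v_i$. With a suitable orientation, the increments of $h$ along it sum to $2$. Summing these identities with coefficients $1/r$ gives
\[ X:=\sum_{i=1}^3\sum_za_i(z)\nabla_ih(z)\ge2m(\log R-C), \]
where the $a_i$ are deterministic and $|a_i(z)|\le C/|z-z_l|$ on the annulus around $z_l$. We will show that, for small $s>0$,
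\begin{equation}\label{eq:gd} \langle e^{sX}\rangle\le C^mR^{Cs^2m}. \end{equation}
Then $\langle1\rangle\le C^mR^{(Cs^2-2s)m}$, and the proposition follows by fixing $s$ small.

By H\"older's inequality, it suffices to treat one value of $i$, say $i=1$. Let $Y_y$ be the sum of $a_1(z)\nabla_1h(z)$ over $y_1(z)=y-1$. Cauchy--Schwarz and \eqref{eq:vstrip}, with $\xi_y=12sY_y$, give
\[ \big\langle e^{3s\sum_yY_y}\big\rangle\le C^m\big\langle e^{72s^2\sum_yY_y^2}\big\rangle^{1/2}. \]
For each $l$, group the rows meeting the $l$th annulus according to the integer $k$ with $2^k\le1+|y-y_1(z_l)|<2^{k+1}$. There are at most $Cm\log R$ groups in total. By Jensen's inequality, it suffices to bound the expression in which each group is replaced by $2^{k+1}$ copies of one of its rows $y(l,k)$. With independent standard Gaussians $\mathsf Z_{l,k}$, that expression is
\[ \mathbb E\,\Big\langle\exp\Big(Cs\sum_{l,k}\mathsf Z_{l,k}2^{k/2}Y_{y(l,k)}\Big)\Big\rangle. \]

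Now substitute $\nabla_1h(z)=-\nabla_2h(z-v_2)-\nabla_3h(z+v_1)$, and separate the two terms by Cauchy--Schwarz. For $j\in\{2,3\}$, each chosen row meets each row $u$ of direction $j$ in one site. The term with $\nabla_j$ is therefore a sum $\frac12\sum_u\xi_u$ as in \eqref{eq:vstrip}, with
\[ \|\xi_u\|_\infty\le Cs\sum_k\frac{|\mathsf Z_{l,k}|\,2^{k/2}}{2^k+|u-y_j(z_l)|}, \]
where $l$ is the only index whose ball meets row $u$. We have
\[ \sum_{u\in\Z}\frac{2^{(k+k')/2}}{(2^k+|u|)(2^{k'}+|u|)}\le C(1+|k-k'|)2^{-|k-k'|/2}, \]
so that $\sum_u\|\xi_u\|_\infty^2\le Cs^2\sum_{l,k}\mathsf Z_{l,k}^2$. By \eqref{eq:vstrip}, the expression above is at most
\[ C^m\,\mathbb E\exp\Big(Cs^2\sum_{l,k}\mathsf Z_{l,k}^2\Big)\le C^mR^{Cs^2m}. \]
This is \eqref{eq:gd}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:col}}\label{sec:final}

It remains to prove part (b). A \emph{passage of height $t$} is a path in $\HH$ of diameter at most $4t$ that enters a strip of height $t$ through one boundary row, stays inside the strip, and exits through the other. Its first and last edges cross these rows. A path that starts in a triangle at $p$ and leaves $\Lambda(p,t+1)$ contains a passage of height $t$ within that ball. Indeed, stop the path when it first leaves the ball, and keep its final crossing of the strip of height $t$ along the side of exit.

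Let $D$ be large, and set
\[ \gamma=c_0/20,\qquad K=\lceil(\log D)^{4/\gamma}\rceil. \]
A passage of height $t$ is \emph{sparse} if it can be covered by $K^{2-\gamma}$ balls of radius $t/K$. A passage of height $D$ is \emph{dense} if it contains at least $D^{2-3\gamma}$ bends.

\begin{lemma}\label{lem:dich}
Every passage of height $D$ is dense, or contains a sparse passage of some height $t\in[D^\gamma,D]$.
\end{lemma}

\begin{proof}
Suppose that the second alternative fails. Let $\mathcal N(r)$ be the largest number of points of the passage at mutual distances greater than $r$. Let $t\in[D^\gamma,D/10]$ be an integer. Within distance $t+2$ of any of its points, the passage contains a passage of height $t$. The latter is not sparse, so it has more than $K^{2-\gamma}$ points at mutual distances greater than $t/K$. Hence $\mathcal N(t/K)\ge K^{2-\gamma}\mathcal N(5t)$.

Start from $t=\lfloor D/10\rfloor$, and replace $t$ by $\lfloor t/5K\rfloor$ for as long as it stays at least $D^\gamma$. The final value of $t$ satisfies
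\[ \mathcal N(5t)\ge D^{(1-\gamma)(2-\gamma)-o(1)}\ge D^{2-3\gamma}. \]
This yields $D^{2-3\gamma}$ disjoint passages of height $t$. Each contains a bend, because a path without bends is a straight zigzag and would be sparse.
\end{proof}

Thus $\Arm(p,D+1)$ is covered by at most $D^C$ events. Each asks for a dense passage of height $D$, or a sparse passage of a given height $t\in[D^\gamma,D]$, that lies in $\Lambda(p,D+1)$ and has a given direction and given end edges. By \eqref{eq:sub} and \eqref{eq:change}, it suffices to prove the following.

\begin{quote}
Let $A$ be the event that $\omega$ contains a passage of one of these two kinds, across a given strip $S$ and with given end edges. Then $\zeta_S(A)\le D^{-a}$, for any fixed $a$ and all large $D$.
\end{quote}

We may assume that $S=\{0\le y_1\le t\}$, where $t=D$ in the dense case. Let $e$ be the bottom edge of the passage. Fix $\P\in\cG$ and a large $k$. On $A^{[k]}$, consecutive passages share an edge, so they form a single path. This path stays in the \emph{tube} of points at horizontal distance at most $4t$ from $e$. Number the passages from $0$. For even $j$, the $j$th one is within distance $4t$ of $e+\frac j2tv_1$. The balls of radius $5t$ around these points, for $j$ a multiple of $40$, have disjoint images under each $y_i$.

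\medskip\noindent\textbf{The dense case.} Let $o_-$ and $o_+$ be sites bordering the first and last edges of the column. We use the $k'=\lfloor k/40\rfloor-1$ passages numbered $40,80,\dots,40k'$. Fix an even $m$ and let $R=\sqrt D$. In each of these passages, choose $m$ bends one after another, so that the balls of radius $R$ around them have disjoint images under each $y_i$. Each choice excludes only $O(D^{3/2})$ bends. So, for large $D$, every configuration in $A^{[k]}$ admits at least $(D^{2-3\gamma}/2)^{mk'}$ such choices. The number of possible choices over all configurations is at most $(CD^2)^{mk'}$. Proposition~\ref{prop:vortex} gives
\[ \P(A^{[k]})\le\big(CD^{3\gamma-c_0/2}\big)^{mk'}\le D^{-\gamma mk'}. \]
Hence $\zeta_S(A)\le D^{-\gamma m/40}$, and $m$ is arbitrary.

\medskip\noindent\textbf{The sparse case.} \emph{Closing the path into a loop.} Let $q$ be a site of row $0$ at distance $kt/4+O(1)$ to the left of $e$. Consider the wedge at $q$ between the angles $0$ and $\pi/3$. Its oblique side meets the tube near row $kt/2$. Follow the path from $e$ until it first crosses this side, and fix the most likely of the at most $Ct$ edges at which it can do so. This defines an event $E$, determined in the wedge, with $\P(E)\ge\P(A^{[k]})/Ct$. On $E$, a path crosses the wedge inside the tube, and its part below row $\lfloor k/4\rfloor t$ consists of the first $\lfloor k/4\rfloor$ sparse passages of the column.

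Apply \eqref{eq:RP} to the oblique side, and then to the row through $q$ at angle $2\pi/3$. Discard the fourth copy of $E$, and apply \eqref{eq:RP} to row $0$. We obtain $\P'\in\cG$ such that the event $E^*$ that $E$ and its five mirror images all occur satisfies
\begin{equation}\label{eq:ring} \P'(E^*)\ge\big(\P(A^{[k]})/Ct\big)^8. \end{equation}
On $E^*$, the six paths form a loop $\Gamma$ around $q$. Within the wedge, sites to the left of the tube are inside $\Gamma$, and sites to its right are outside. Let $o_-$ be a site bordering $e$, and let $o_+$ be a site bordering the top edge of the last of the $\lfloor k/4\rfloor$ passages. We use the passages whose numbers are multiples of $40$ between $40$ and $k/4-41$.

\medskip\noindent\emph{Finding windows.} Fix one of these passages and let $\rho=t/K$. Consider the sites in the middle third of its strip that are at horizontal distance at most $5t$ from $e$. Call such a site \emph{clear} if its distance from $\Gamma$ exceeds $5\rho$. As the passage is sparse, at most $CK^{2-\gamma}\rho^2$ of these sites are not clear. Hence at least half of the rows have at most $R=CtK^{-\gamma}$ sites that are not clear. Each such row contains a clear site $z$ inside $\Gamma$ and a clear site $z'$ outside $\Gamma$ with $|z-z'|\le R+1$, both close to the passage.

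Let $C_1$ be a large constant. We can select $n_0\ge cK^\gamma$ of these rows at mutual distances at least $4C_1R$. Among the corresponding sites $z$, take a maximal subset whose values of $y_2$ are $C_1R$ apart. If it has fewer than $\sqrt{n_0}$ elements, then at least $\sqrt{n_0}$ of the sites have $y_2$ in a single interval of length $2C_1R$. Since $y_3=-y_1-y_2$, their values of $y_3$ are then $C_1R$ apart. In either case we have $cK^{\gamma/2}$ sites $z$ that are $C_1R$ apart both in $y_1$ and in $y_j$, for one $j\in\{2,3\}$.

For each of them, consider the cells spanned by $v_1$ and $v_j$ that contain $z$ or $z'$, and the averages over these cells of the indicator of the interior of $\Gamma$. At a size in $(\rho/2,\rho]$, the two averages are $1$ and $0$. At a size in $[2R,4R]$, the two cells coincide or touch. There are $O(\log K)$ sizes in between. The averages over a cell and over its parent differ by at most twice the largest jump between siblings. So there is a window of type $(1,j)$ or $(j,1)$, of size between $\rho/2$ and $4R$ and within distance $CR$ of $z$, across which the indicator has a jump of modulus at least $c/\log K$.

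Do this for every passage in use, and keep the most frequent of the four types. If $C_1$ is large, we obtain at least $ckK^{\gamma/2}\ge ck\log^2D$ windows of one type, whose neighborhoods are separated in both of its directions. These windows are determined by $\omega$. They belong to a deterministic collection of at most $CkK^2$ windows.

\medskip\noindent\emph{Sampling the heights.} Put $L=\log(\rho/2)$ and $\delta=L^{-1/20}$, and note that $\frac\gamma2\log D\le L\le\log D$. We work in the two-sided model on an optimal sequence defining $\P'$. Fix $\omega\in E^*$, and require that $h(o_-)=0$ and that the height on the other side of $\Gamma$ be $1$. By \eqref{eq:nu}, this has mass $\frac12\P_{\Omega_N}(\omega)$, and it forces $h(o_+)\in\{0,1\}$.

Given this, the martingale property shows that $\varphi$ has conditional mean $0$ at every site on one side of $\Gamma$, and $\tanh\lambda$ at every site on the other side. The conditional mean of the jump of $\varphi$ across each selected window therefore has modulus at least $c\tanh\lambda/\log K\ge2\delta$. This is where we use that $n>2$.

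Jumps are bounded by $2$, so each has modulus at least $\delta$ with conditional probability at least $\delta/2$. With conditional probability at least $\delta/4$, this happens in a fraction at least $\delta/4$ of the windows, and hence in at least $m=k\lceil\log D\rceil$ of them. There are at most $(CK^2)^m$ ways to choose $m$ windows from the deterministic collection. Proposition~\ref{prop:wall} now gives
\[ \frac\delta8\,\P'(E^*)\le C(CK^2)^m\exp(-mL^{1/8})\le C\exp(-mL^{1/8}/2), \]
since $\log K=O(\log\log D)$. Combining this with \eqref{eq:ring} and letting $k\to\infty$, we conclude that
\[ \zeta_S(A)\le D^{-L^{1/8}/16}. \]
As $L\to\infty$ with $D$, this completes the proof. \qed

\begin{remark}
The factor $C^{\log^*r}$ in Theorem~\ref{thm:main} comes from the constant lost at each use of \eqref{eq:rec}. A version of Theorem~\ref{thm:col} for two-dimensional families of balls, rather than for columns, would give exponential decay by a Peierls argument. Our method does not provide this, because Lemma~\ref{lem:strip} allows only one odd function in each strip.
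\end{remark}

\end{document}
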